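\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{main}{Main Theorem}
\newtheorem*{coro}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\Mah}{\operatorname{Mah}}
\newcommand{\Ot}{\widetilde O}

\title{Sturm's Problem: root isolation in almost linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sylvester devised his sums in order to understand the polynomials with which
Sturm counts and separates the roots of an equation. For an integer polynomial
of degree $d$ with $\tau$-bit coefficients, the best known methods for these
tasks need about $d^2\tau$ bit operations, which is $d$ times the size of the
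input. Is the extra factor necessary? We prove that it is not: {\em all\/}
complex roots can be isolated with $(d\tau)^{1+o(1)}$ bit operations in the worst
case. The algorithm is deterministic for square-free polynomials and randomized
in general. The same bound follows for counting real roots, for finding the
signs of one polynomial at the real roots of another, and for the Cauchy index.
\end{abstract}

\section{Introduction}

Let $f\in\Z[x]$ be a polynomial of degree $d$ whose coefficients have at most
$\tau$ bits. To {\em isolate\/} its roots is to compute pairwise disjoint discs,
one around each distinct root. Sturm's theorem solves the real version of this
problem by means of the remainder sequence of $f$ and $f'$. \citet{sylv} treated
an arbitrary pair $f,g$ and wrote the remainders, suitably normalized, as double
sums over the roots. By \citet{DHKS}, all these sums are expressed by the
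subresultants of $f$ and $g$ and their cofactors, the last sum being
$\Res(f,g)\,fg$.

We study here the cost of the problem for which this theory was created. The
following bounds on the number of bit operations are known, where $\Ot$ hides
logarithmic factors:
\begin{enumerate}
\item[(1)] Subresultants give the number of real roots of $f$, and the Cauchy
index of $g/f$ when $g$ has the same size as $f$, in $\Ot(d^2\tau)$
\citep[cf.][]{Rei,LR}. Combined with bisection, they isolate the real roots in
$\Ot(d^4\tau^2)$ \citep[cf.][]{Dav,DSY}.

\item[(2)] Numerical factorization isolates the complex roots of a square-free
$f$ in $\Ot(d^3\tau)$ \citep[cf.][]{Sch}, and in $\Ot(d^2\tau)$ with the
algorithm of \citet{Pan}. To our knowledge this is the best worst-case bound so
far, even for counting the real roots.

\item[(3)] Algorithms that adapt to the geometry of the roots achieve
$\Ot(d^3+d^2\tau)$ \citep[cf.][]{MSW,SM,BSSY}.

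\item[(4)] Better bounds hold for well-conditioned polynomials
\citep[cf.][]{Mor}, for random polynomials \citep[cf.][]{ETT}, and when only the
integer roots are wanted \citep[cf.][]{FN}.
\end{enumerate}

The bound $\Ot(d^2\tau)$ is often called nearly optimal. Indeed, two roots of
$x^d-2(ax-1)^2$ can agree to $\Theta(d\tau)$ bits, and at this precision one
application of Horner's rule already costs $d^2\tau$. The input, however, has
only about $d\tau$ bits.

\bigskip
\noindent We close this gap, and our contribution has two parts:

\begin{itemize}
\item {\bf Complexity}: The Main Theorem below isolates all roots in time almost
linear in the size of the input. Nothing is assumed about the conditioning of
$f$ or about the relative size of $d$ and $\tau$.

\item {\bf Locality}: We show that short Taylor expansions of $f$, at many points
and to many different precisions, can be computed at a cost almost linear in
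their total size and that of $f$. We then select the expansions so that each
root is paid for at its own precision. No remainder sequence is computed over
$\Z$. The total precision is controlled by the resultant, a product over the
roots that is a non-zero integer.
\end{itemize}

To state the result, we call a complex number {\em dyadic\/} if it lies in
$\Z[\frac12,\mathrm i]$. For a root $\alpha$ of $f$, we write $m_\alpha$ for its
multiplicity and $\sep(\alpha)$ for its distance to the nearest different root
($\infty$ if there is none). Bit operations are counted on a random access
machine with logarithmic cost, and logarithms are to base $2$.

\begin{main}
Let $f\in\Z[x]$ have degree $d\ge2$ and coefficients of at most $\tau$ bits, let
$b\ge0$ be an integer, and set $N:=d(\tau+b+\log d)$. With
$$N\cdot 2^{O(\sqrt{\log N\log\log N})}=N^{1+o(1)}$$
bit operations one can compute, for every distinct complex root $\alpha$ of $f$,
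the multiplicity $m_\alpha$ and a disc that contains $\alpha$, has dyadic center
and radius, and has radius at most $\min\{2^{-b},\sep(\alpha)/8\}$. The algorithm
is
$$\left\{\begin{array}{ll}
\mbox{deterministic}&\mbox{ if $f$ is known to be square-free,}\\[1mm]
\mbox{randomized, with error probability at most } 2^{-b}/d&\mbox{ for arbitrary } f.
\end{array}\right.$$
\end{main}

These discs are pairwise disjoint. Applying the theorem to a product answers the
questions for which the sequences of Sturm and Sylvester are used.

\begin{coro}
Let $f,g\in\Z[x]$ be non-zero, of degrees at most $d$, with coefficients of at
most $\tau$ bits. Isolating intervals for the real roots of $f$, the sign of $g$
at each of these roots, and the Cauchy index of $g/f$ can be computed with
$(d\tau)^{1+o(1)}$ bit operations. The algorithm is deterministic if $fg$ is known
to be square-free, and errs with probability at most $1/(2d)$ in general.
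\end{coro}

Several ingredients come from earlier work. Lemma~\ref{KU} and
Theorem~\ref{taylor} adapt to long numbers the method of \citet{KU} for modular
composition. Each local problem is solved by the algorithm of \citet{Pan}.
Expanding $f$ on discs that shrink towards the unit circle is the idea of
\citet{Mor}; in Proposition~\ref{cover} the discs and their precisions are made
to depend on $f$. Amortizing over the roots by means of a resultant goes back to
\citet{Mah} and \citet{Dav}, and Lemma~\ref{amort} is close to estimates of
\citet{MSW}. Recovering a factor from its logarithmic derivative is a device
used by \citet{Sch}.

We add two remarks on what is not proved. The factor $N^{o(1)}$ comes from large
tables. We do not know how to replace it by a power of $\log N$, and we make no
claim of practical efficiency. Also, we have not derandomized the case of
multiple roots, where random choices enter only through Lemma~\ref{w}.

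\section{Proof}

We write $\|p\|$ for the sum of the moduli of the coefficients of a polynomial
$p$, $\Delta(c,\rho)$ for the closed disc with center $c$ and radius $\rho$, and
$$M_p(c,\rho):=\max_{x\in\Delta(c,\rho)}|p(x)|,\qquad \log^+u:=\max\{0,\log u\}.$$
Let $D=2^h$ be the least power of two greater than $d$, so that $h\ge2$. Until the
proof of the Main Theorem we assume that $\tau$ is an integer and that
\begin{equation}\label{norm}
f(0)\ne0,\qquad \|f\|\le2^\tau,\qquad \tau\ge16h,\qquad N=d\tau .
\end{equation}
In particular $\log N=O(\tau)$. We abbreviate
$X\cdot2^{O(\sqrt{\log N\log\log N})}$ by $O^*(X)$. Every batch of data that we
consider has total size $N^{O(1)}$, so this notation absorbs all logarithmic
factors.

We use freely that the following operations have a cost linear in the size of
their input and output, up to logarithmic factors: multiplication of integers
and of polynomials, division of integers, Taylor shifts, simultaneous modular
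reduction, Chinese remaindering, and polynomial gcds over a prime field
\citep[see][]{vzGG}. The same holds for sorting and for finding the connected
components of a graph.

\medskip
Our first task is to evaluate $f$ at long arguments. Set
$$v:=\big\lceil\sqrt{\log N/\log\log N}\,\big\rceil,\qquad
k:=\big\lceil(d+1)^{1/v}\big\rceil,\qquad e:=vk .$$
Then $e=O^*(1)$ and $d<k^v\le2^v(d+1)$. Hence, for every constant $C$,
\begin{equation}\label{table}
(Ce\log N)^{v+2}=O^*(d).
\end{equation}

\begin{lem}\label{KU}
Let $F\in\Z[X_0,\dots,X_v]$ have total degree at most $e$, at most $d+1$ terms,
and $\|F\|\le2^{2\tau}$. Let $a_1,a_2,\dots\in\Z^{v+1}$, where the coordinates of
$a_i$ have at most $B_i$ bits and $B_i\ge\tau$. Set $B:=\sum_iB_i$. Then all the
integers $F(a_i)$ can be computed with $O^*(N+B)$ bit operations.
\end{lem}

\begin{proof}
We apply Chinese remaindering three times.

First we cut the long points into short ones. The integer $F(a_i)$ has $O(eB_i)$
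bits. List the primes up to $O(eB)$ and split them into consecutive groups whose
products $Q_1,Q_2,\dots$ have between $\tau$ and $O(\tau)$ bits. Then $F(a_i)$ is
determined by its residues modulo the first $O(eB_i/\tau)$ of the $Q_l$, and
$F(a_i)\equiv F(a_i\bmod Q_l)\pmod{Q_l}$. So, at cost $O^*(B)$, the problem is
reduced to evaluating $F$ {\em over\/} $\Z$ at $R=O(eB/\tau)$ points whose
coordinates have $O(\tau)$ bits.

These $R$ values have $O(e\tau)$ bits, so they are determined by their residues
modulo the primes $p\le P_1$, for some $P_1=O(e\tau)$. For each such $p$, replace
the coefficients of $F$ and the coordinates of the points by their residues in
$[0,p)$, and regard the result again as an evaluation problem over $\Z$. The
reductions and the reconstruction cost $O^*((d+R)\tau)=O^*(N+B)$.

The values in the problem attached to $p$ are at most $(d+1)p^{e+1}$. They are
determined by their residues modulo the primes $p'\le P_2$, where
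$e<P_2=O(e\log N)$. For each pair $(p,p')$ we tabulate the reduced polynomial on
the whole of $(\Z/p'\Z)^{v+1}$. Horner's rule, applied to one variable at a time,
does this in $O(vP_2^{v+2})$ operations modulo $p'$, which is $O^*(d)$ by
(\ref{table}). We then look up the $R$ values. The total over all pairs is
$P_1P_2\cdot O^*(d+R)=O^*(N+B)$.
\end{proof}

A {\em request\/} is a tuple $(c,\rho,q,L)$, where $q\ge1$ and $L\ge\tau$ are
integers, $c$ is dyadic, $\rho$ is a power of two, $c$ and $\rho$ have $O(L)$
bits, and $(|c|+\rho)^d\le2^L$.

\begin{thm}\label{taylor}
Let $g\in\Z[x]$ satisfy $\deg g\le d$ and $\|g\|\le2^{2\tau}$. Given a batch of
requests, one can compute for each of them the first $q$ coefficients of
$g(c+\rho y)\in\C[y]$, with errors at most $2^{-L}$, at a total cost of
$$O^*\Big(N+\sum qL\Big).$$
\end{thm}

\begin{proof}
Writing the exponents in base $k$ gives $g(x)=G(x,x^k,\dots,x^{k^{v-1}})$, where
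$G$ has the same coefficients as $g$ and total degree at most $e$. Let
$F:=X_0^e\,G(X_1/X_0,\dots,X_v/X_0)$. This polynomial is the same for all requests.

Fix a request. We work in $\C[y]/(y^q)$, where $\|\cdot\|$ is submultiplicative.
Put $\xi:=c+\rho y$ and $\theta:=\max\{1,|c|+\rho\}$, so that $\|\xi^j\|\le\theta^j$
and $\theta^d\le2^L$. Let $P$ be a large constant multiple of $L$. For each $j\le v$
with $k^{j-1}\le d$, compute an approximation $\xi_j$ of $\xi^{k^{j-1}}$ by binary
powering, rounding the coefficients to $2^{-P}\Z[\mathrm i]$ after each product.
The other variables do not occur in $G$, and for them we put $\xi_j:=0$. If the
error in a power $\xi^l$ is measured relative to $\theta^l$, each of the
$O(\log d)$ products multiplies it by at most $3$ and adds at most $q2^{-P}$. Hence
$$\|\xi_j-\xi^{k^{j-1}}\|\le\theta^dd^{O(1)}q2^{-P}\le2^{-P/2},$$
and, comparing monomial by monomial,
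$$\|G(\xi_1,\dots,\xi_v)-g(\xi)\|\le\|g\|\,\theta^d\big((1+2^{-P/2})^e-1\big)\le2^{-L-1}.$$
These computations cost $O^*(qL)$.

It remains to find $G(\xi_1,\dots,\xi_v)=2^{-eP}F(2^P,2^P\xi_1,\dots,2^P\xi_v)$.
Lift each $2^P\xi_j$ to $Y_j\in\Z[\iota,y]$, of degree at most $1$ in an
indeterminate $\iota$ that stands for $\mathrm i$, and of degree less than $q$ in
$y$. The polynomial $F(2^P,Y_1,\dots,Y_v)$ has degree at most $e$ in $\iota$, and
its coefficients have modulus less than $2^{T-1}$ for some $T=O(eL)$. It can
therefore be read from its value at $\iota=2^T$, $y=2^{(e+1)T}$. This is the value
of $F$ at one integer point whose coordinates have $O(e^2qL)$ bits.
Lemma~\ref{KU} computes these values for all requests together. We then set
$\iota=\mathrm i$, truncate modulo $y^q$, and round to $O(L)$ bits.
\end{proof}

We next pass from expansions to roots. Let $F\in\C[x]$ be non-zero, of degree at
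most $d$. A {\em chart\/} for $F$ is a tuple $(c,\rho,a,n)$, where $c$ is dyadic
with $|c|\le2$, $\rho\le4$ is a power of two, and $a\ge3$, $n\ge1$ are integers,
such that
\begin{equation}\label{chart}
M_F(c,2^a\rho)\le2^{an}M_F(c,\rho).
\end{equation}
Its {\em disc\/} is $\Delta(c,\rho)$. The following estimate is of a classical type.

\begin{lem}\label{minmod}
Let $(c,\rho,a,n)$ be a chart for $F$. Then $F$ has at most $6n$ roots in
$\Delta(c,4\rho)$, counted with multiplicity. If $0<\delta\le1$ and
$x\in\Delta(c,2\rho)$ is at distance at least $\delta\rho$ from all roots, then
$$|F(x)|\ge(\delta/24)^{6n}M_F(c,\rho).$$
\end{lem}

\begin{proof}
Let $\varphi(y):=F(c+\rho y)/M_F(c,\rho)$, and choose $y_0$ with $|y_0|\le1$ and
$|\varphi(y_0)|=1$. By (\ref{chart}) and Hadamard's three circles theorem,
$|\varphi|\le8^n$ on $\Delta(0,8)$. The factor
$b_{R,\zeta}(y):=R(y-\zeta)/(R^2-\bar\zeta y)$ has modulus $1$ on $|y|=R$, and
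$|b_{8,\zeta}(y_0)|\le2/3$ if $|\zeta|\le4$. So if $\varphi$ has $l$ zeros in
$\Delta(0,4)$, the maximum principle gives $1\le8^n(2/3)^l$, whence $l\le6n$.

Let $\psi$ be the quotient of $\varphi$ by the product of the $b_{4,\zeta}$ over its
zeros with $|\zeta|<4$. The function $u:=3n-\log|\psi|$ is harmonic and
non-negative for $|y|<4$, and $u(y_0)\le3n$. For $|y|\le2$, Harnack's inequality
gives $u(y)\le3u(0)\le5u(y_0)\le15n$, that is, $|\psi(y)|\ge4^{-6n}$. At
$y=(x-c)/\rho$, each factor $b_{4,\zeta}$ has modulus at least $\delta/6$.
\end{proof}

We recall the theorem of \citet[Theorem~2.1.1]{Pan}, see also \citet{MSW}. Let $P$
have degree $q$, leading coefficient $P_q$, and all its zeros in $\Delta(0,1)$, and
let $B\ge q\log q$. Then one can compute, deterministically and with $\Ot(qB)$ bit
operations, dyadic numbers $z_1,\dots,z_q$ such that
$\|P-P_q\prod_j(x-z_j)\|\le2^{-B}\|P\|$. The condition on the zeros is easily
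removed.

\begin{lem}\label{pan}
Let $q\ge2$, and let $\tilde p\ne0$ have degree at most $q$ and dyadic coefficients
of $O(B)$ bits. With $\Ot(q(q+B))$ bit operations one can compute all zeros, which
lie in $\mathbb Q(\mathrm i)$, of some polynomial $p$ of degree at most $q$ with
$\|p-\tilde p\|\le2^{-B}\|\tilde p\|$.
\end{lem}

\begin{proof}
By Parseval's identity, a numerical fast Fourier transform finds a dyadic $y_0$
with $O(\log q)$ bits such that $|y_0|\le1$ and $|\tilde p(y_0)|\ge\|\tilde p\|/(4q)$.
Since $|\tilde p'|\le3q\|\tilde p\|$ on $\Delta(0,1+1/q)$, there is no zero within
$\varepsilon$ of $y_0$, where $\varepsilon$ is the largest power of two below
$1/(12q^2)$. Thus $P(x):=x^q\tilde p(y_0+\varepsilon/x)$ has degree $q$ and all its
zeros in $\Delta(0,1)$. On polynomials of degree at most $q$, the linear map
$\tilde p\mapsto P$ and its inverse have norm $2^{O(q\log q)}$. We apply Pan's
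theorem to $P$ with precision $O(B+q\log q)$ and transform back. The zeros obtained
are the $y_0+\varepsilon/z_j$ with $z_j\ne0$.
\end{proof}

Let $A$ be a set of roots of $F$. A {\em $t$-list\/} for $(F,A)$ is a list of
dyadic numbers of $O(t)$ bits that admits a map $z\mapsto\alpha_z$ onto $A$ with
$|z-\alpha_z|\le2^{-t}$, under which every root is taken as many times as its
multiplicity in $F$.

\begin{thm}\label{solve}
Let $t\ge16h$ be an integer, and consider a family of charts for $F$ with
$\rho\ge2^{-t/2}$, $a\le t$, and centers of $O(t)$ bits. For each chart put
$q:=\lceil24nt/a\rceil$. Suppose that for each chart and some constant
$\gamma\ne0$, which may depend on the chart and need not be known, we are given
the first $q$ coefficients of $\gamma F(c+\rho y)$, as dyadic numbers of $B$ bits,
with errors at most $2^{-23nt}|\gamma|M_F(c,\rho)$. Then at cost
$$O^*\Big(\sum q(B+nt)\Big)$$
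one can compute a $t$-list for $(F,A)$, where $A$ contains every root in the discs
$\Delta(c,\rho)$ and is contained in the union of the discs $\Delta(c,2\rho)$.
\end{thm}

\begin{proof}
Put $\kappa:=2^{-t}/(16D)$ and $\eta:=\kappa/(2D)$. Let $U$ be the union of the open
discs of radius $\eta$ around the roots of $F$. Each connected component of $U$
has diameter less than $\kappa$.

Fix a chart and write $M:=|\gamma|M_F(c,\rho)$. By Cauchy's inequalities, the
coefficient of $y^j$ in $\gamma F(c+\rho y)$ has modulus at most
$\min\{1,2^{a(n-j)}\}M$. We have $(a-1)q\ge16nt$ and $q\le8nt$. So for $|y|\le2$ the
terms with $j\ge q$ contribute at most $2^{an+1-(a-1)q}M\le2^{-14nt}M$, and the
errors in the given coefficients contribute at most $2^{q-23nt}M\le2^{-14nt}M$.
Apply Lemma~\ref{pan} to the given polynomial, with precision $O(B+nt)$, and return
to the variable $x$. We obtain the zeros of a polynomial $p$ such that
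$$|\gamma F-p|<2^{-12nt}M\quad\mbox{on }\Delta(c,2\rho).$$
Since $\eta/(24\rho)\ge2^{-t-2h-12}\ge2^{-2t}$, Lemma~\ref{minmod} shows that
$|\gamma F-p|<|\gamma F|$ on $\Delta(c,2\rho)\setminus U$. Hence every zero of $p$ in
$\Delta(c,2\rho)$ lies in $U$. Moreover, by Rouch\'e's theorem, $p$ and $F$ have
equally many zeros in each component of $U$ that is contained in $\Delta(c,2\rho)$.

We now merge the charts. Let $W$ be the list of the zeros of all the polynomials
$p$ in their respective discs $\Delta(c,2\rho)$, each labeled by its chart. Take a
grid of squares of side $\kappa$, and link two points of $W$ if their squares are
equal or touch. The classes generated by these links are found by sorting the
occupied squares. For a class $K$, let $U_K$ be the union of the components of $U$
that meet $K$. Points of $W$ in the same component are linked. Therefore the sets
$U_K$ are disjoint and $K=W\cap U_K$.

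Assign to each point of $W$ a root within $\eta$ of it. The roots assigned to linked
points are within $3\kappa+2\eta\le4\kappa$ of each other, and there are at most $d$
roots. So $U_K$ has diameter at most
$4\kappa(d-1)+2\kappa\le2^{-t-2}$, which is at most $\rho/4$ for every chart.

Suppose that $K$ has a point lying in the disc $\Delta(c,3\rho/2)$ of its own chart.
We choose one such chart and output the points of $K$ with this label, rounded
with error at most $2^{-t-1}$. Since $U_K\subset\Delta(c,2\rho)$, these points are
as many as the roots of $F$ in $U_K$, counted with multiplicity, and each is within
$2^{-t}$ of all those roots. The other classes are discarded. Finally, if a root
lies in the disc of a chart, its component lies in $\Delta(c,3\rho/2)$ and contains
a zero of the corresponding $p$. Hence this root belongs to $U_K$ for a class that
is kept.
\end{proof}

The first application locates all roots in the unit disc to a low precision. One
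chart with $n=d$ would cost about $d(\tau+d)$, which is too much when $\tau$ is
small.

\begin{prop}\label{cover}
At cost $O^*(N)$ one can compute charts $(c,\rho,3,n)$ for $f$ whose discs cover
$\Delta(0,1+1/D)$ and which satisfy
\begin{equation}\label{weight}
\sum n(\tau+n)=O(Nh).
\end{equation}
At the same cost one can compute an $s_0$-list for $(f,A)$, where
$s_0:=16h(h+4)$ and $A$ contains every root in $\Delta(0,1+1/D)$.
\end{prop}

\begin{proof}
For $0\le j\le h$ put
$$\mathcal A_j:=\{x:1-2^{-j}\le|x|\le1-2^{-j-1}\},\qquad
\rho_j:=2^{-j-5},\qquad n_j:=2^{h-j+4}.$$
Let $C_j$ be the set of those $c\in\rho_j\Z[\mathrm i]$ for which $\Delta(c,\rho_j)$
meets $\mathcal A_j$. There are $O(2^j)$ such discs, they cover $\mathcal A_j$, and
$\Delta(c,8\rho_j)\subset\Delta(0,1)$. For $c\in C_j$ set
$\ell(c):=\tau-\log M_f(c,\rho_j)$.

The function $\tau-\log|f|$ is non-negative on the unit disc, and $\ell(c)$ is its
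minimum on $\Delta(c,\rho_j)$. Since $|f(0)|\ge1$, Jensen's formula shows that its
mean on every circle centered at $0$ is at most $\tau$. The discs of level $j$ have
bounded overlap and lie in an annulus of area $O(2^{-j})$ inside the unit disc.
Integrating over this annulus gives
\begin{equation}\label{jensen}
\sum_{c\in C_j}\ell(c)=O(2^j\tau).
\end{equation}

We estimate $\ell(c)$ by tests with $n=16,32,\dots,n_j$, stopping at the first
success. The test submits the request $(c,\rho_j,n,\tau+3n)$ for $f$, and succeeds
if one of the computed coefficients has modulus at least $2^{\tau-n}$. In case of
success, Cauchy's inequalities give $\ell(c)\le2n$. The coefficient of $y^i$ in
$f(c+\rho_jy)$ has modulus at most $2^\tau8^{-i}$, so in case of failure
$$M_f(c,\rho_j)\le n2^{\tau-n+1}+2^{\tau-3n+1}\le2^{\tau-n/2},$$
that is, $\ell(c)\ge n/2$. Call $c$ {\em good\/} if some test succeeds and
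{\em bad\/} otherwise, and let $n(c)$ be the last value tried. Then
$n(c)\le\min\{n_j,16+4\ell(c)\}$. By (\ref{jensen}),
\begin{equation}\label{level}
\sum_{c\in C_j}n(c)\big(\tau+n(c)\big)=O(2^jn_j\tau)=O(N).
\end{equation}
Running the tests in $O(h)$ batches, one for each value of $n$, therefore costs
$O^*(N)$ by Theorem~\ref{taylor}. Also, $C_j$ has $O(2^j\min\{1,\tau/n_j\})$ bad
points.

If $C_0$ has a bad point, then $d=O(\tau)$ by (\ref{jensen}), and we use the single
chart $(0,2,3,d)$. Otherwise we use:
\begin{itemize}
\item the {\em small\/} chart $(c,\rho_j,3,n(c))$, for each good $c\in C_j$;
\item the {\em large\/} chart $(c,2^{2-j},3,2n_j)$, for each good $c\in C_j$ such
that either $j=h$ or some bad point of $C_{j+1}$ is within $2^{1-j}$ of $c$.
\end{itemize}
Small charts satisfy (\ref{chart}) because $M_f(c,8\rho_j)\le2^\tau$ and
$\ell(c)\le2n(c)$. Large charts satisfy it because
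$$M_f(c,2^{5-j})\le2^\tau(1+2^{5-j})^d\le2^{\tau+3n_j},\qquad
M_f(c,2^{2-j})\ge2^{\tau-2n_j}.$$
At every level, including $j=h$, there are $O(2^j\min\{1,\tau/n_j\})$ large charts.
They contribute $O(2^jn_j\tau)=O(N)$ to the sum in (\ref{weight}). Together with
(\ref{level}), this proves (\ref{weight}).

To check the covering, let $x=|x|\omega$ with $|\omega|=1$ and $|x|\le1+1/D$. If $x$
lies in some $\mathcal A_i$, put $x_i:=x$. Otherwise put $i:=h$ and
$x_h:=(1-2^{-h})\omega$. For $j<i$ put $x_j:=(1-2^{-j})\omega$, and for all $j\le i$
choose $c_j\in C_j$ within $\rho_j$ of $x_j$. Then $|x-c_j|\le2^{2-j}$ and
$|c_{j+1}-c_j|\le2^{1-j}$. If all the $c_j$ are good, then $x$ is covered by a chart
centered at $c_i$. If $c_{j+1}$ is the first bad one, then $x$ is covered by the
large chart centered at $c_j$.

All our charts satisfy $\rho\ge2^{-h-5}$, $M_f(c,\rho)\ge2^{-2n}$ and
$(|c|+\rho)^d\le2^n$. So the requests $(c,\rho,8ns_0,\tau+25ns_0)$ supply the data
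for Theorem~\ref{solve} with $t=s_0$ and $\gamma=1$. By (\ref{weight}), the cost is
$O^*(N)$.
\end{proof}

Our next goal is to bound the precision that the roots can demand. Write
$f^{[m]}:=f^{(m)}/m!\in\Z[x]$, and for a root $\alpha$ of $f$ set
$$\lambda(\alpha):=\log^+\frac1{|f^{[m_\alpha]}(\alpha)|},\qquad
\mu(\alpha):=\tau+\lambda(\alpha)+m_\alpha h .$$
From now on, sums and products over roots run over the distinct roots.

\begin{lem}\label{amort}\
\begin{enumerate}
\item[(i)] We have $\sum_\alpha m_\alpha^2=O(Nh)$ and
$\sum_\alpha m_\alpha\mu(\alpha)=O(Nh^2)$.
\item[(ii)] Let $\alpha$ be a root with $|\alpha|\le1+1/D$, and let $s\ge16h$. The
roots $\beta\ne\alpha$ with $|\beta-\alpha|\le2^{-s/8}$ have total multiplicity at
most $32\mu(\alpha)/s$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By Lemma~\ref{minmod} and (\ref{weight}), the roots in the unit disc satisfy
$\sum m_\alpha^2\le36\sum n^2=O(Nh)$. For the other roots we apply this to
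$x^df(1/x)$.

Let $S_m\in\Z[x]$ be the primitive square-free polynomial whose roots are the roots
of $f$ of multiplicity $m$, and let $l_m$ be its leading coefficient. Then
$$\Res(S_m,f^{[m]})=l_m^{\,d-m}\prod_{m_\alpha=m}f^{[m]}(\alpha)$$
is a non-zero integer, and $|f^{[m]}(\alpha)|\le2^{\tau+mh}\max\{1,|\alpha|\}^d$. In
terms of the Mahler measure $\Mah(S_m)=|l_m|\prod_{m_\alpha=m}\max\{1,|\alpha|\}$,
this gives
$$\sum_{m_\alpha=m}\lambda(\alpha)\le d\log\Mah(S_m)+\sum_{m_\alpha=m}(\tau+mh).$$
We multiply by $m$ and add. Since $\prod_m\Mah(S_m)^m\le\Mah(f)\le\|f\|\le2^\tau$, we
get $\sum m_\alpha\lambda(\alpha)\le2N+h\sum m_\alpha^2$, and (i) follows.

(ii) On $\Delta(\alpha,1/D)$ we have $|f|\le2^\tau(1+2/D)^d\le2^{\tau+3}$. Let $l$ be
the total multiplicity in question. Jensen's formula for
$f(x)/(x-\alpha)^{m_\alpha}$ on this disc yields
$$|f^{[m_\alpha]}(\alpha)|\le2^{\tau+3}D^{m_\alpha}(2^{-s/8}D)^l
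\le2^{\tau+3+m_\alpha h-ls/16}.$$
Hence $ls/16\le\mu(\alpha)+3\le2\mu(\alpha)$.
\end{proof}

To separate the roots we work with $S:=\prod_\alpha(x-\alpha)$. Its coefficients may
be much longer than those of $f$, so we reach it only through
$$w:=f\,\frac{S'}{S}=\sum_\alpha\frac{f}{x-\alpha}.$$
If $f$ is square-free, then $w=f'$ and the following lemma is not needed.

\begin{lem}\label{w}
We have $w\in\Z[x]$ and $\|w\|\le2^{2\tau}$. A randomized algorithm computes $w$ at
cost $O^*(N)$, with error probability at most $2^{-4\tau}$.
\end{lem}

\begin{proof}
By Gauss's lemma, $f=G\tilde S$ with $G,\tilde S\in\Z[x]$ and $\tilde S$ a constant
multiple of $S$. Thus $w=G\tilde S'\in\Z[x]$. The coefficients of $f/(x-\alpha)$ have
modulus at most $\|f\|$, as one sees by dividing in decreasing powers if
$|\alpha|\le1$ and in increasing powers otherwise. So those of $w$ have modulus at
most $d2^\tau$, and $\|w\|\le d^22^\tau\le2^{2\tau}$.

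Let $p$ be a prime that does not divide the leading coefficient of $f$. The degree
of the gcd of $f$ and $f'$ modulo $p$ is the corank of their Sylvester matrix modulo
$p$, and it is at least $\deg G$. Call $p$ {\em lucky\/} if equality holds. In that
case the gcd is $G\bmod p$ up to a constant, and it gives $w\bmod p$ at cost
$O^*(d)$ for $p\le N^{O(1)}$. All unlucky primes divide one non-zero minor of the
Sylvester matrix, so by Hadamard's inequality there are at most $4N$ of them.

List the first $16N$ primes that do not divide the leading coefficient. Choose
$8\tau$ distinct ones at random, and keep those for which the gcd has least degree.
The probability that $6\tau$ or more of the chosen primes are unlucky is at most
$2^{8\tau}4^{-6\tau}=2^{-4\tau}$. Otherwise we keep at least $2\tau$ primes, all
lucky, and Chinese remaindering gives $w$.
\end{proof}

\begin{lem}\label{expand}
Suppose that $w$ is given. Consider a batch of tuples $(c,\rho,q,B)$, where $c$ is
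dyadic and $\rho$ is a power of two, both of $O(B)$ bits, $|c|+\rho\le1+2/D$,
$q\le d^{O(1)}$, and no root of $f$ is within $\rho/(32D)$ of $c$. Then the first $q$
coefficients of every $S(c+\rho y)/S(c)$ can be computed with errors at most
$2^{-B}$, at a total cost of
$$O^*\Big(N+\sum q\Big(\tau+q+B+\log^+\frac1{|f(c)|}\Big)\Big).$$
\end{lem}

\begin{proof}
We first evaluate $f(c)$ by Theorem~\ref{taylor}, starting with $L=\tau+B$ and
doubling $L$ until the computed value has modulus at least $2^{2-L}$. This takes
$O(\log N)$ batches and determines $|f(c)|$ within a factor of $2$.

Let $\Phi:=f(c+\rho y)/f(c)$ and $\Psi:=S(c+\rho y)/S(c)$. Both are products of at
most $d$ factors $1+\rho y/(c-\alpha)$. So the coefficient of $y^j$ in each of the
power series $\Phi^{\pm1}$, $\Psi^{\pm1}$ has modulus at most $(32D^2)^j$, and in the
reciprocal of a truncation of $\Psi$ it has modulus at most $(64D^2)^j$. By the
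definition of $w$,
$$\Psi=\exp\int_0^y\frac{\rho\,w(c+\rho u)}{f(c)\,\Phi(u)}\,du .$$
Newton's iterations for the reciprocal and the exponential \citep[cf.][]{Bre}
evaluate this formula modulo $y^q$ with $O(h^2)$ sums, products, truncations,
derivations and integrations of series. Each exact intermediate result can be
written in terms of the series just estimated with boundedly many such operations,
so it has norm $2^{O(qh)}$. Each operation therefore amplifies errors by a factor
of at most $2^{O(qh)}$. Hence it suffices to know the expansions of $f$ and $w$
modulo $y^q$, and to compute, with
$$L=O\big(\tau+B+qh^3+\log^+(1/|f(c)|)\big)$$
bits. Theorem~\ref{taylor} provides these expansions.
\end{proof}

We can now separate the roots. The precision is doubled repeatedly, and a root is
dropped as soon as it is seen to be alone.

\begin{thm}\label{separate}
Suppose that $w$ is given. Let $r\le1+1/D$ be a positive rational number of $O(h)$
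bits such that $\big||\alpha|-r\big|\ge D^{-5}$ for every root $\alpha$. At cost
$O^*(N)$ one can compute, for each distinct root $\alpha$ with $|\alpha|<r$, exactly
one triple $(z,s,m_\alpha)$, where $z$ is dyadic with $O(s)$ bits and
$$|z-\alpha|\le2^{-s},\qquad\sep(\alpha)>2^{-s/2},\qquad s\ge4\tau .$$
\end{thm}

\begin{proof}
The algorithm runs in rounds with parameters $a$ and $s=16ha$. In the first round
$a=h+4$, so that $s=s_0$, and $a$ doubles from each round to the next. Put
$s_1:=\max\{2s_0,4\tau\}$.

A round starts with a list $Z$ attached to a set $A$ of roots of modulus less than
$r$, and it maintains the following conditions:
\begin{itemize}
\item $A$ contains every root with $|\alpha|<r$ and $\sep(\alpha)\le2^{-s/4}$;
\item $Z$ is an $s$-list for $(f,A)$ in the first round, and for $(S,A)$ afterwards.
\end{itemize}
The first list consists of the points of modulus less than $r$ in the list of
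Proposition~\ref{cover}, so the first set $A$ consists of all roots with
$|\alpha|<r$. We stop when $Z$ is empty. Since $2^{-s/8}<D^{-5}$, the first condition
implies that
\begin{equation}\label{closed}
\mbox{every root within $2^{-s/4}$ of an element of $A$ belongs to $A$.}
\end{equation}

For $0\le j\le h$ put $\sigma_j:=s/2-1-2ja$, so that $\sigma_j\ge s/4$. Divide the
plane into half-open squares with corners in $2^{-\sigma_j}\Z[\mathrm i]$. The
{\em block\/} of a square is its union with its eight neighbors. For $z\in Z$, let
$\nu_j(z)$ be the number of entries of $Z$ in the block of the square containing
$z$. This block contains all points within $2^{-\sigma_j}$ of $z$, and only points
within $3\cdot2^{-\sigma_j}$ of $z$. The numbers $\nu_j(z)$ are found by sorting.

\smallskip
{\em Retiring points.} If $s\ge s_1$, we retire every $z$ with $\nu_0(z)=1$ and
output $(z,s)$. No other entry is then within $2^{1-s/2}$ of $z$, so (\ref{closed})
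gives $\sep(\alpha_z)>2^{-s/2}$. The other points are called {\em active}. Their
roots form a set $A'$ that satisfies the first condition above with $2s$ in place
of $s$.

\smallskip
{\em Choosing charts.} Let $z$ be active. Since $1\le\nu_j(z)\le d<2^h$ for all $j$,
there is a $j<h$ with $\nu_{j+1}(z)\le2\nu_j(z)$. We select the square of side
$2^{-\sigma_j}$ that contains $z$, for one such $j$. Each selected square receives
one chart, however many points select it.

Consider a square selected by $z$, and put $\nu:=\nu_j(z)$ and
$\rho:=2^{2-\sigma_j}$. On its lower edge take $\nu+1$ points with spacing
$\rho/(8D)$, starting at the left corner. Each entry of $Z$ is at distance less than
$\rho/(16D)$ from at most one of them, and only the $\nu$ entries in the block can
be so close. We can thus pick one of these points, $c$, at distance at least
$\rho/(16D)$ from all of $Z$. Since $2^{-s}<\rho/(32D)$, it follows from
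(\ref{closed}) that no root is within $\rho/(32D)$ of $c$. The roots of the $\nu$
entries in the block lie in $\Delta(c,\rho)$.

We claim that $(c,\rho,a,3\nu)$ is a chart for $S$. A root within
$2^{2a-3}\rho=2^{-\sigma_{j+1}-1}$ of $c$ belongs to $A$ by (\ref{closed}), and it has
an entry within $2^{-\sigma_{j+1}}$ of $z$. So there are at most
$\nu_{j+1}(z)\le2\nu$ such roots. Write $S=S_{\rm in}S_{\rm out}$, where $S_{\rm in}$
collects them. Since $\deg S_{\rm in}\le2\nu$, we have
$M_{S_{\rm in}}(c,2^a\rho)\le2^{2a\nu}M_{S_{\rm in}}(c,\rho)$. If $\beta$ is a root of
$S_{\rm out}$ and $x\in\Delta(c,2^a\rho)$, then $(x-\beta)/(c-\beta)$ differs from $1$
by at most $2^{3-a}\le1/(2d)$. Hence $1/2\le|S_{\rm out}(x)/S_{\rm out}(c)|\le2$, and
$$M_S(c,2^a\rho)\le4\cdot2^{2a\nu}M_S(c,\rho)\le2^{3a\nu}M_S(c,\rho).$$

\smallskip
{\em The next list.} We apply Theorem~\ref{solve} to these charts, with $F=S$,
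$t=2s$ and $\gamma=1/S(c)$. Here $q=O(\nu h)$ and $|\gamma|M_S(c,\rho)\ge1$, so
Lemma~\ref{expand} supplies the data with $B=O(\nu s)$. We obtain a $2s$-list for
$(S,A'')$, where $A'\subset A''$, and $A''\subset A$ by (\ref{closed}). We delete the
entries within $2^{1-s}$ of a point retired in this round. These are exactly the
entries of the roots in $A''\setminus A'$, so what remains is a $2s$-list for
$(S,A')$.

\smallskip
{\em The size of a round.} We claim that in every round
\begin{equation}\label{round}
\sum_{z\in Z}\big(\mu(\alpha_z)+m_{\alpha_z}s\big)=O(Nh^3).
\end{equation}
In the first round this is Lemma~\ref{amort}(i). In later rounds each root has at
most one entry, so it suffices to bound $\sum_{\alpha\in A}m_\alpha s$. If $s<2s_1$,
this sum is at most $2ds_1=O(Nh)$. If $s\ge2s_1$, then in the previous round each
root had one entry, retirement was allowed, and no $\alpha\in A$ was retired. So
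each $\alpha\in A$ has a different root $\beta$ within $2^{3-s/4}\le2^{-s/8}$, and
$|\beta|<r$. Grouping the $\alpha$ according to $\beta$ and using both parts of
Lemma~\ref{amort}, we get
$$\sum_{\alpha\in A}m_\alpha s\le32\sum_\beta\mu(\beta)=O(Nh^2).$$
This proves (\ref{round}). It follows that $s=O(Nh^3)$ as long as $Z$ is not empty.
So there are $O(\log N)$ rounds, every root is eventually retired, and all the
sorting and grid operations cost $O^*(N)$.

\smallskip
{\em The cost of the charts.} Fix a chart, and let $\alpha$ be the root of any of the
$\nu$ entries in its block. Let $l$ be the total multiplicity of the other roots
within $2d\rho$ of $\alpha$. As $2d\rho\le2^{-s/8}$, Lemma~\ref{amort}(ii) gives
$ls\le32\mu(\alpha)$. Since $\nu\le m_\alpha+l$, we obtain
$$\nu s=O\big(\mu(\alpha)+m_\alpha s\big).$$
Next, consider the identity
\begin{equation}\label{product}
f(x)=f^{[m_\alpha]}(\alpha)\,(x-\alpha)^{m_\alpha}
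\prod_{\beta\ne\alpha}\Big(\frac{x-\beta}{\alpha-\beta}\Big)^{m_\beta}
\end{equation}
at $x=c$. We have $|c-\alpha|\ge2^{-s}$. The quotient attached to $\beta$ has modulus
at least $1-1/(2d)$ if $|\alpha-\beta|>2d\rho$, and at least $1/(64D^2)$ otherwise.
Therefore
$$\log^+\frac1{|f(c)|}\le\lambda(\alpha)+m_\alpha s+l(2h+6)+1
=O\big(\mu(\alpha)+m_\alpha s\big).$$
Thus the chart contributes $O^*\big(\nu(\mu(\alpha)+m_\alpha s)\big)$ to the costs in
Lemma~\ref{expand} and Theorem~\ref{solve}. This holds for each of the $\nu$ entries.
Averaging over them, the contribution is $O^*(1)$ times the part of the sum
(\ref{round}) that comes from the block. An entry lies in at most $9h$ selected
blocks. So the round costs $O^*(N)$.

\smallskip
{\em Multiplicities.} Let $z$ be retired at precision $s$, and put $\alpha:=\alpha_z$
and $x:=z+2^{-3s/4}$. Since $\sep(\alpha)>2^{-s/2}$,
\begin{equation}\label{mult}
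\Big|(x-z)\frac{f'(x)}{f(x)}-m_\alpha\Big|
=\Big|\sum_\beta m_\beta\frac{x-z}{x-\beta}-m_\alpha\Big|\le d\,2^{1-s/4}<\frac14 .
\end{equation}
By (\ref{product}), $|f(x)|\ge2^{-\lambda(\alpha)-m_\alpha s-1}$. So $m_\alpha$ is
determined by the values of $f(x)$ and $f'(x)$ to $O(\mu(\alpha)+m_\alpha s)$ bits. We
compute them by Theorem~\ref{taylor}, finding the precision by doubling as in
Lemma~\ref{expand}. By (\ref{round}), this costs $O^*(N)$ in each round.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
We replace $\tau$ by $\tau+b+16h$, which changes $N$ by at most a constant factor and
ensures that $\|f\|\le2^\tau$. All non-zero roots then satisfy
$2^{-\tau}\le|\alpha|\le2^\tau$. If $0$ is a root, we output it with its multiplicity
and a disc of radius $0$, and divide $f$ by the corresponding power of $x$. This does
not affect the other roots, because their discs will have radius at most
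$2^{-\tau-3}$. The case of degree at most $1$ is immediate, so we may assume
(\ref{norm}).

Compute the list of Proposition~\ref{cover}, which has at most $d$ entries. Among the
$d+1$ numbers $1+i/(2D^2)$, $0\le i\le d$, choose one, $r$, at distance at least
$1/(4D^2)$ from the moduli of all entries. Roots that have no entry have modulus
greater than $1+1/D$. Hence every root satisfies
$$\big||\alpha|-r\big|\ge\frac1{5D^2},\qquad
\Big|\frac1{|\alpha|}-\frac1r\Big|\ge\frac1{20D^2}\ge D^{-5}.$$
We apply Theorem~\ref{separate} to $f$ with radius $r$, and to $x^df(1/x)$ with radius
$1/r$. Every root of $f$ is accounted for exactly once. If $f$ is known to be
square-free, the two polynomials $w$ are derivatives and the algorithm is
deterministic. Otherwise we obtain them from Lemma~\ref{w}, and abort if the time
bound is exceeded. The error probability is at most $2^{1-4\tau}$, which is within
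the stated bound.

For a root with $|\alpha|<r$ we output $\Delta(z,2^{-s})$, which has the required
properties. For a root with $|\alpha|>r$ we have $|z-1/\alpha|\le2^{-s}$ with
$s\ge4\tau$, and so $|1/z-\alpha|\le2^{1-s}|\alpha|^2$. Let $\beta$ be another root. If
$|\beta|\ge|\alpha|/2$, then
$$|\alpha-\beta|=|\alpha||\beta|\,\Big|\frac1\alpha-\frac1\beta\Big|\ge2^{-s/2-1}|\alpha|^2 .$$
If $|\beta|<|\alpha|/2$, the same lower bound holds because $|\alpha|\le2^\tau$. We
output the disc whose center is $1/z$, rounded with error at most $2^{-s}$, and whose
radius is a power of two between $2^{2-s}|\alpha|^2$ and $2^{4-s}|\alpha|^2$. It contains
$\alpha$, and its radius is at most $\min\{2^{-\tau-3},\sep(\alpha)/8\}$. By
(\ref{round}), these inversions cost $O^*(N)$ in total.
\end{proof}

\begin{proof}[Proof of the Corollary]
We may assume that $\deg(fg)\ge2$. Run the algorithm on $fg$ with
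$b=\lceil\log d\rceil$, after enlarging $\tau$ so that $2^\tau$ bounds $\|f\|$, $\|g\|$
and $\|fg\|$. At the points $x$ used in (\ref{mult}) we have
$|f(x)|\ge2^{-\tau-3}|f(x)g(x)|$. So the same formula, applied to the factor $f$, gives
at the same cost the multiplicity in $f$ of each root of $fg$. This applies equally
to the reversed polynomials. We thus know the multiplicity of every root of $fg$ in
$f$ and in $g$.

A root $\alpha$ is real if and only if its disc meets the real axis, because in that
case $|\alpha-\bar\alpha|\le\sep(\alpha)/2$. The projections of these discs to the real
axis are disjoint isolating intervals, which we sort. Moving leftwards from
$+\infty$, the leading coefficients and the multiplicities determine the signs of $f$
and $g$ at all real roots of $fg$ and between them. Finally, the Cauchy index is the
sum, over the real poles of $g/f$ of odd order, of the sign of $g/f$ immediately to
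the right of the pole.
\end{proof}

\end{document}
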